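\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\MT}{\mathbf{MTSO}(2)}
\newcommand{\MU}{\mathbf{MU}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\KSp}{\operatorname{KSp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ch}{\operatorname{ch}}
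\newcommand{\colim}{\operatorname{colim}}
\newcommand{\susp}{\Sigma^{\infty}_{+}}
\newcommand{\wh}{\widehat}
\newcommand{\pf}{\noindent\textbf{Proof:} }

\begin{document}

\title{The Galois action on the stable homotopy of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The absolute Galois group of $\bQ$ acts on the $p$-completed homotopy type of the moduli stack of curves. For abelian varieties, the corresponding action was computed in the stable range by Feng, Galatius and Venkatesh, and it is not abelian at irregular primes. We determine the stable action for curves, at every prime. It factors through the cyclotomic character and is given by Adams operations on the Madsen--Tillmann spectrum. The weights on the homotopy groups are read off from the Adams--Novikov filtration. For odd $p$, we also compute the image of the Torelli map in the symplectic $K$-theory of $\bZ$. In degree $4k-2$, Jacobians account for all Tate classes if and only if the $p$-part of $K_{4k-2}(\bZ)$ is cyclic.
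\end{abstract}

\section{Introduction and overview}

Let $\cM_g$ be the moduli stack of smooth curves of genus $g \geq 3$ and let $\Gamma_g$ be the mapping class group, so that $\cM_g(\bC)$ has the homotopy type of $B\Gamma_g$. Fix a prime $p$ and an embedding $\Qbar \subset \bC$. Put $G := \Gal(\Qbar/\bQ)$ and let $\chi: G \to \bZ_p^{\times}$ be the cyclotomic character. Since $\cM_g$ is defined over $\bQ$, the group $G$ acts on the $p$-completion $\wh{\cM}_g$ of $B\Gamma_g$ (see \cite{Sul}, \cite{Oda} and section \ref{thom}). This space is simply connected, and
$$H^n(\wh{\cM}_g;\bZ/p^r) = H^n(\Gamma_g;\bZ/p^r), \qquad \pi_n(\wh{\cM}_g) = \pi_n(B\Gamma_g^+)\otimes \bZ_p .$$

For large $g$, these groups are known through homotopy theory. Let $\MT$ be the Thom spectrum of $-L$, where $L \to \bC\bP^{\infty}$ is the tautological line bundle. Madsen and Tillmann \cite{MT} defined a map $\alpha: B\Gamma_g \to \Omega^{\infty}\MT$ by a Pontryagin--Thom construction. We write $\Omega^{\infty}_{g}$ for the component in which it lands. By the theorem of Madsen and Weiss \cite{MW} and the stability theorem of Harer and Ivanov \cite{Har}, \cite{Iv},
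\begin{equation}\label{mw}
\alpha_*: H_n(B\Gamma_g;\bZ) \to H_n(\Omega^{\infty}_{g}\MT;\bZ) \quad \text{is an isomorphism for } g \geq 2n+2.
\end{equation}
In particular, the stable rational cohomology is generated by the classes $\kappa_i$. They are algebraic, so $G$ acts on the stable $\bQ_p$-cohomology by powers of $\chi$. This says nothing about the torsion, which is abundant \cite{Gal}, or about extensions between the torsion and the free part.

The moduli stack $\cA_g$ of principally polarized abelian varieties shows that something can be hidden there. Its stable rational cohomology is also generated by algebraic classes. Nevertheless, Feng, Galatius and Venkatesh \cite{FGV} proved that the Galois action on its stable homotopy groups does \emph{not} factor through $\chi$ when $p$ is irregular. For curves, the outer action on fundamental groups has been studied at length, and it is faithful on the Teichm\"uller tower (see \cite{BR} for a recent account). As far as we know, the action on the stable integral homology and homotopy of $\cM_g$ has not been determined before. The purpose of this paper is to determine it and to compare it with the action for $\cA_g$.

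Let $\gM$ be the $p$-completion of $\MT$. The group $\bZ_p^{\times}$ acts on $K(\bZ_p,2)$, and this induces an action on $\gM$ by \emph{Adams operations} $\psi^a$, which we recall in section \ref{adams}. Postnikov truncation is denoted by $\tau_{\leq n}$. Our main result is

\begin{thm}\label{main}
Let $p$ be any prime and $g \geq 2n+4$. Then $\alpha$ induces a $G$-equivariant equivalence
$$\tau_{\leq n}\wh{\cM}_g \simeq \tau_{\leq n}\Omega^{\infty}_{g}\gM ,$$
where $\sigma \in G$ acts on the right-hand side by $\psi^{\chi(\sigma)}$.
\end{thm}

Equivariance is meant in the homotopy coherent sense, with $G$ regarded as a discrete group. The theorem shows that the stable action is abelian. This remains true with marked points and symplectic coefficients. Let $\pi: \cC \to \cM_g$ be the universal curve and $V := R^1\pi_*(\bZ/p^r)$.

\begin{cor}\label{cohomology}
The group $G_0 := \Gal(\Qbar/\bQ(\mu_{p^{\infty}}))$ acts trivially on
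\begin{itemize}
\item $H^n(\cM_{g,\Qbar};\bZ/p^r)$, if $g \geq 2n+4$,
\item $H^n(\cM_{g,j,\Qbar};V^{\otimes l})$, if $j \geq 1$, $l \geq 0$ and $g \geq 2(n+l)+4$.
\end{itemize}
\end{cor}

On the homotopy groups, we can say which powers of $\chi$ occur and where.

\begin{thm}\label{weights}
Let $n \geq 2$ and $g \geq 2n+4$. The Adams--Novikov filtration $F^s$ on $\pi_n(\wh{\cM}_g) \cong \pi_n(\gM)$ is finite and $G$-stable. The quotient $F^s/F^{s+1}$ is zero if $n+s$ is odd. If $n+s$ is even, $G$ acts on it by $\chi^{(n+s)/2}$.
\end{thm}

Now let $p$ be odd. The stable homotopy groups of the $p$-completion of $\cA_g$ are the symplectic $K$-groups $\KSp_n(\bZ;\bZ_p)$. The Torelli map $\cM_g \to \cA_g$ induces $G$-equivariant homomorphisms
$$t_n: \pi_n(\gM) \to \KSp_n(\bZ;\bZ_p), \qquad n \geq 1.$$
The standard representation of $\Sp_{2g}(\bZ)$ and the Chern character of the Hodge bundle give an isomorphism of groups \cite{FGV}
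$$(c_B,c_H): \KSp_{4k-2}(\bZ;\bZ_p) \cong K_{4k-2}(\bZ;\bZ_p) \times \bZ_p .$$
The nonabelian part of the Galois action lives in this degree, so Theorem \ref{main} forces Jacobians to miss it. The second main result says exactly what they miss. Write $B_{2k}/2k = N_k/D_k$ in lowest terms, where $B_2 = 1/6$, $B_4 = -1/30, \ldots$ are the Bernoulli numbers.

\begin{thm}\label{torelli}
Let $p$ be odd. Then $t_n$ is surjective unless $n \equiv 2 \pmod 4$. The image of $t_{4k-2}$ is $0 \times N_k\bZ_p$, so that its cokernel is $K_{4k-2}(\bZ;\bZ_p) \oplus \bZ_p/N_k$.
\end{thm}

The first nonzero cokernel is $(\bZ/691)^2$, in degree $22$. We do not treat the Torelli map at the prime $2$. Call $y \in \KSp_{4k-2}(\bZ;\bZ_p)$ a \emph{Tate class} if $\sigma y = \chi(\sigma)^{2k-1}y$ for all $\sigma \in G$.

\begin{cor}\label{tate}
Let $p$ be odd. The image of $t_{4k-2}$ consists of Tate classes. Its index in the group of all Tate classes is the order of $K_{4k-2}(\bZ;\bZ_p)$ divided by its exponent. Hence every Tate class lies in the image if and only if $K_{4k-2}(\bZ;\bZ_p)$ is cyclic.
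\end{cor}

The cyclicity of these groups is an open problem, and it would follow from Vandiver's conjecture \cite[VI.10]{Wei}.

The idea behind Theorem \ref{main} is to replace Euclidean space by projective space in the construction of $\alpha$, after which every step is defined over $\bQ$. The tools for this are borrowed. We use deformation to the normal cone as in the purity theorem of Morel and Voevodsky \cite{MV}, and the algebraic form of Atiyah duality (compare \cite{Hu}, \cite{Riou}). The identification of Galois symmetries with Adams operations goes back to Sullivan \cite{Sul}. Adams operations on projective spectra were used in \cite{MT} and \cite{MS} to obtain splittings. The closest earlier results to Theorem \ref{torelli} are Tillmann's splitting of the image of $J$ off the stable mapping class group \cite{Til}, and the divisibility theorems for the $\kappa_i$ and the Hodge classes in \cite{GMT} and \cite{Mad}.

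Section \ref{thom} sets up Thom spectra with a Galois action. In section \ref{adams}, we study the operations $\psi^a$ and compute their weights. Theorems \ref{main} and \ref{weights} and Corollary \ref{cohomology} are proved in section \ref{proofmain}, and the results on the Torelli map in section \ref{end}.

\section{Thom spectra of varieties}\label{thom}

By a \emph{$G$-space} we mean a functor from $BG$ to the $\infty$-category of spaces. A \emph{$G$-spectrum} is a functor from $BG$ to $p$-complete spectra. All suspension spectra, smash products and colimits of spectra are $p$-completed, and $\bS$ is the $p$-complete sphere spectrum. A $G$-map is an equivalence as soon as its underlying map is one.

\subsection{Completions}

Let $X$ be a smooth variety over $\bQ$, or the stack $\cM_g$. The \'etale homotopy type of $X_{\Qbar}$ is a pro-space with an action of $G$. Let $\wh{X}$ be the limit of its $p$-profinite completion. Then $X \mapsto \wh{X}$ is a functor to $G$-spaces, and there is a natural map $X(\bC) \to \wh{X}$. The comparison theorem (\cite{AM}, \cite{Fr}, and \cite{Oda} for $\cM_g$) says that $X(\bC)$ and the \'etale homotopy type of $X_{\Qbar}$ have the same profinite completion.

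We call $X$ \emph{admissible} if $X(\bC)$ is connected and has a perfect fundamental group. In this case $X(\bC)^+$ is simply connected and of finite type, and $\wh{X}$ is its usual $p$-completion. Thus $X(\bC) \to \wh{X}$ is a mod $p$ homology equivalence, and $H^*(\wh{X};\bZ/p^r)$ is the \'etale cohomology of $X_{\Qbar}$ with its Galois action. Also $\wh{X \times Y} \simeq \wh{X} \times \wh{Y}$ for admissible $X$ and $Y$.

Products of admissible varieties are admissible. The following operations do not change the fundamental group, and so they preserve admissibility as well: passing to a bundle of affine spaces, blowing up a smooth subvariety, and removing a closed subset of codimension at least $2$.

If $U \subset X$ is open and both are admissible, we define the $G$-spectrum
$$X/U := \operatorname{cofibre}(\susp \wh{U} \to \susp \wh{X}).$$
Its underlying spectrum is the completed suspension spectrum of the pair $(X(\bC),U(\bC))$. For a vector bundle $E$ of rank at least $2$ on an admissible variety, we set $\Th(E) := E/(E-0)$. In particular, there is $\bS(m) := \bA^m/(\bA^m-0)$ for $m \geq 2$. Its underlying spectrum is a sphere of dimension $2m$, so it is invertible.

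\subsection{Collapse maps and duality}

\begin{lem}\label{purity}
Let $Z \subset X$ be a smooth closed subvariety of codimension at least $2$ with normal bundle $\nu$, and suppose that $Z$ and $X$ are admissible. Then there is an equivalence of $G$-spectra $X/(X-Z) \simeq \Th(\nu)$, whose underlying equivalence is the one given by a tubular neighbourhood.
\end{lem}

\pf Let $D$ be the blow-up of $X \times \bA^1$ along $Z \times 0$. It contains $Z \times \bA^1$ as a strict transform. The fibre over $1$ and the open part $\nu \subset \bP(\nu \oplus \cO)$ of the exceptional divisor give maps of pairs
$$(X,X-Z) \to (D, D - Z \times \bA^1) \leftarrow (\nu,\nu-0).$$
All six varieties are admissible. Both maps are transverse to $Z \times \bA^1$, and they restrict to the homotopy equivalences $Z \times 1 \to Z \times \bA^1 \leftarrow Z \times 0$. By the Thom isomorphism, they induce equivalences of $G$-spectra. To identify the underlying equivalence, choose a tubular neighbourhood of $Z \times \bA^1$ which restricts to tubular neighbourhoods in $X$ and in $\nu$. \qed

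\medskip
Let $P := \bP^N$, and let $\tilde{P}$ be the variety of idempotent matrices of rank one and size $N+1$. It is affine, and the map $\rho: \tilde{P} \to P$ which takes a matrix to its image is a bundle of affine spaces (Jouanolou's device \cite{Jou}). Since $\tilde{P}$ is affine, we can choose a vector bundle $E$ on it, of rank at least $2$, and an isomorphism
\begin{equation}\label{triv}
\rho^*T_P \oplus E \cong \cO^m .
\end{equation}
This identifies the underlying spectrum of $\Th(E) \wedge \bS(m)^{-1}$ with the completion of the Thom spectrum $P(\bC)^{-T_P}$.

\begin{prop}\label{fundamental}
There is a $G$-map $u: \bS(m) \to \Th(E)$ whose underlying map is the $2m$-fold suspension of the Pontryagin--Thom map $\bS \to P(\bC)^{-T_P}$.
\end{prop}

\pf Let $Z \subset E \times P$ be the set of pairs $(0_x,\rho(x))$ with $x \in \tilde{P}$. It is a closed subvariety isomorphic to $\tilde{P}$, with normal bundle $E \oplus \rho^*T_P \cong \cO^m$. It is disjoint from $(E-0) \times P$. So Lemma \ref{purity} gives $G$-maps
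$$\Th(E) \wedge \susp\wh{P} \to (E \times P)/(E \times P - Z) \simeq \Th(\cO^m \to \tilde{P}) \to \bS(m).$$
The underlying map is the collapse onto the diagonal of $P(\bC)$, which is a perfect pairing by Atiyah duality \cite{At}. Therefore its adjoint is an equivalence of $G$-spectra from $\Th(E)$ to the function spectrum $F(\susp\wh{P},\bS(m))$. Let $u$ be the map induced by $\wh{P} \to *$. Under Atiyah duality, the dual of the constant map is the Pontryagin--Thom map. \qed

\section{Adams operations on the Madsen--Tillmann spectrum}\label{adams}

For a map of spaces $f: Y \to X$, let $S^f$ be the local system of $p$-complete spectra on $X$ whose value at $x$ is the cofibre of $\susp f^{-1}(x) \to \bS$. Here $f^{-1}(x)$ is the homotopy fibre. The construction is natural in $f$, so it applies to equivariant maps. We use the description of Thom spectra as colimits of local systems \cite{ABGHR}.

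Let $K := K(\bZ_p,2)$ and let $f_0: * \to K$ be the base point. The fibres of $f_0$ are $p$-completed circles. Hence $S^{f_0}$ is invertible, and its values are completed $2$-spheres. The map $\bC\bP^{\infty} \to K$ is a mod $p$ homology equivalence, and it pulls $S^{f_0}$ back to the completed spherical fibration of $L$. By the Thom isomorphism,
$$\gM \simeq \colim_{K}\,(S^{f_0})^{-1}.$$
The space of based self-equivalences of $K$ is the discrete group $\bZ_p^{\times}$. So $\bZ_p^{\times}$ acts on the arrow $f_0$, and therefore on $\gM$. This defines the operations $\psi^a$. We write $\chi^*\gM$ for the $G$-spectrum obtained by restricting along $\chi$.

Smash the cofibre sequence which defines $S^{f_0}$ with $(S^{f_0})^{-1}$ and take the colimit over $K$. The result is a $\bZ_p^{\times}$-equivariant cofibre sequence
\begin{equation}\label{cofibre}
\Sigma^{-2}\bS \longrightarrow \gM \stackrel{\omega}{\longrightarrow} \susp K \stackrel{\partial}{\longrightarrow} \Sigma^{-1}\bS .
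\end{equation}
The first term is the inverse of the value of $S^{f_0}$ at the base point. Thus $\psi^a$ has degree $a^{-1}$ on the two outer terms. It follows that
\begin{equation}\label{homologyweight}
\psi^a \text{ acts on } H_{2i}(\gM;\bZ_p) \cong \bZ_p \text{ by } a^i, \text{ for all } i \geq -1 .
\end{equation}

\subsection{Comparison with the Galois action}

Let $0 \to L \to \cO^m \to Q \to 0$ be the tautological sequence on $\bP^{m-1}$, where $m \geq 3$.

\begin{prop}\label{target}
There is a $G$-map $\Th(Q) \wedge \bS(m)^{-1} \to \chi^*\gM$ whose underlying map is the completion of the inclusion $(\bC\bP^{m-1})^{-L} \to \MT$.
\end{prop}

\pf Let $X \to \bP^{m-1}$ be Jouanolou's affine bundle. It induces equivalences on completions and on Thom spectra, so we may work over $X$, where $\cO^m = L \oplus Q$. Consider the open subvarieties
$$U_1 := (L-0) \times_X Q, \qquad U_2 := L \times_X (Q-0)$$
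of $L \oplus Q$. Their union is the complement of the zero section. The varieties $X$, $U_1$, $U_2$, $U_1 \cap U_2$ and $U_1 \cup U_2$ are simply connected; note that $L-0$ has the homotopy type of $S^{2m-1}$. By the fibre lemma of \cite{BK}, the homotopy fibres of the last four completions over $\wh{X}$ are the completions of
$$S^1, \qquad S^{2m-3}, \qquad S^1 \times S^{2m-3}, \qquad S^{2m-1}.$$
For $W = L$, $Q$ or $\cO^m$, let $S^W$ be the $G$-equivariant local system attached to $\wh{W-0} \to \wh{X}$. The list of fibres shows that $\wh{U_1 \cap U_2}$ is the fibre product of $\wh{U}_1$ and $\wh{U}_2$ over $\wh{X}$. It also shows that the resulting map from the fibrewise join of $\wh{U}_1$ and $\wh{U}_2$ to $\wh{U_1 \cup U_2}$ is a mod $p$ homology equivalence on fibres. So there is an equivariant equivalence $S^L \wedge S^Q \simeq S^{\cO^m}$. The right-hand side is constant with value $\bS(m)$. Taking colimits, we obtain
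$$\Th(Q) \wedge \bS(m)^{-1} \simeq \colim_{\wh{X}}\,(S^L)^{-1}.$$

Now apply $\tau_{\leq 2}$ to the arrow $\wh{L-0} \to \wh{X}$. The source becomes contractible and the target becomes $K(\pi_2\wh{X},2)$, so we get the arrow $f_0$. The group $G$ acts on $\pi_2\wh{X} = H_2(\wh{X};\bZ_p) = \bZ_p(1)$ by $\chi$. As the automorphism space of $f_0$ is discrete, the induced coherent action on $f_0$ is the one given by $\chi$. The truncation map is an equivalence on the homotopy fibres of the two arrows: both are of type $K(\bZ_p,1)$, with fundamental group $\pi_2\wh{X}$. Hence $S^L$ is equivariantly the pullback of $S^{f_0}$ along $\wh{X} \to K$. The induced map of colimits is the required $G$-map. On underlying spaces, $X(\bC) \simeq \bC\bP^{m-1} \to K$ is the restriction of $\bC\bP^{\infty} \to K$, which gives the last assertion. \qed

\subsection{Weights}

\begin{prop}\label{anweights}
The Adams--Novikov filtration $F^s$ on $\pi_n(\gM)$ is finite and is preserved by $\psi^a$. The quotient $F^s/F^{s+1}$ vanishes if $n+s$ is odd. Otherwise $\psi^a$ acts on it by $a^{(n+s)/2}$.
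\end{prop}

\pf We write $\MU$ for the completed complex bordism spectrum, and $x$ for its complex orientation. The orientation $a^{-1}[a](x)$ defines a ring map $\Psi^a: \MU \to \MU$. The logarithm of the corresponding formal group law is $a^{-1}\log(ax)$, so $\Psi^a$ acts on $\pi_{2j}\MU$ by $a^j$. Being unital, $\Psi^a$ induces a self-map $\overline{\Psi}{}^a$ of the cofibre $\overline{\MU}$ of the unit.

The filtration is defined by the tower $\Sigma^{-s}\overline{\MU}{}^{\wedge s} \wedge \gM$. Its $s$th term is $(s-3)$-connected, so the filtration is finite. The maps $(\overline{\Psi}{}^a)^{\wedge s} \wedge \psi^a$ form a self-map of the tower, which is $\psi^a$ for $s=0$. Thus $F^s/F^{s+1}$ is an equivariant subquotient of
$$\pi_{n+s}(\MU \wedge \overline{\MU}{}^{\wedge s} \wedge \gM),$$
on which we act by $\Psi^a \wedge (\overline{\Psi}{}^a)^{\wedge s} \wedge \psi^a$. All factors have only even cells, so these groups are torsion free and concentrated in even degrees. The action can therefore be computed rationally. There it is a tensor product of actions on the factors, each of which is $a^j$ in degree $2j$. For $\gM$ this is (\ref{homologyweight}). \qed

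\section{The Madsen--Tillmann map is Galois equivariant}\label{proofmain}

\subsection{The proof of Theorem \ref{main}}

We first replace the stack by a variety. The direct image of the third power of the relative canonical bundle is a vector bundle of rank $5g-5$ on $\cM_g$. Let $B \to \cM_g$ parametrize the surjections from $\cO^{N+1}$ onto this bundle, for some large $N$. Such a surjection embeds the curve in $P = \bP^N$. In this way, $B$ is a $\mathbb{G}_m$-torsor over a locally closed subscheme of the Hilbert scheme of $P$. So $B$ is a smooth variety over $\bQ$, and its universal curve $\pi: C \to B$ is a closed subvariety of $B \times P$.

The fibres of $B(\bC) \to B\Gamma_g$ are complex Stiefel manifolds, whose connectivity tends to infinity with $N$. We take $N$ so large that this map is $(n+2)$-connected. The fundamental groups of $B(\bC)$ and $C(\bC)$ are the mapping class groups of the closed and of the once-marked surface. Both are perfect for $g \geq 3$ \cite[\S 5.1]{FM}. Hence $B$ and $C$ are admissible, and
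\begin{equation}\label{approx}
\tau_{\leq n}\wh{B} \to \tau_{\leq n}\wh{\cM}_g
\end{equation}
is an equivalence of $G$-spaces.

Let $\tilde{P}$, $E$ and $m$ be as in (\ref{triv}). Put
$$\tilde{C} := C \times_P \tilde{P} \subset B \times \tilde{P} \subset B \times E .$$
This is an affine bundle over $C$, so it is admissible. Its normal bundle in $B \times E$ is $\nu = (T_P/T_{\pi}) \oplus E$, where $T_\pi$ is the vertical tangent bundle and pullbacks are suppressed. By (\ref{triv}), $T_{\pi} \subset T_P \subset \cO^m$ is a line subbundle with quotient $\nu$. It defines a morphism $\gamma: \tilde{C} \to \bP^{m-1}$ over $\bQ$ with $\gamma^*L = T_{\pi}$ and $\gamma^*Q = \nu$. Proposition \ref{fundamental} and Lemma \ref{purity} now give $G$-maps
\begin{align*}
\susp\wh{B} \wedge \bS(m) \stackrel{1 \wedge u}{\longrightarrow} \susp\wh{B} \wedge \Th(E) &\simeq (B \times E)/(B \times (E-0))\\
&\to (B \times E)/(B \times E - \tilde{C}) \simeq \Th(\nu) \stackrel{\gamma}{\longrightarrow} \Th(Q).
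\end{align*}
Smash with $\bS(m)^{-1}$ and compose with the map of Proposition \ref{target}. We obtain a $G$-map $\susp\wh{B} \to \chi^*\gM$, and by adjunction a map of $G$-spaces
$$\wh{\alpha}: \wh{B} \to \Omega^{\infty}\chi^*\gM .$$

By the descriptions of the underlying maps in \ref{purity}, \ref{fundamental} and \ref{target}, the underlying stable map is the completion of
$$\susp B(\bC) \to \susp B(\bC) \wedge P(\bC)^{-T_P} \to C(\bC)^{-T_{\pi}} \to \MT .$$
The first two arrows are the collapse maps for the fibrewise embeddings $B(\bC) \times P(\bC) \subset B(\bC) \times \bR^d$ and $C(\bC) \subset B(\bC) \times P(\bC)$. Their composite is the collapse map for $C(\bC) \subset B(\bC) \times \bR^d$. The third arrow is induced by the classifying map of $T_{\pi}$. This is the definition of $\alpha$ for the surface bundle $\pi$. So $\wh{\alpha}$ is the completion of $B(\bC) \to B\Gamma_g \to \Omega^{\infty}_{g}\MT$.

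If $g \geq 2n+4$, then by (\ref{mw}) the map $B\Gamma_g^+ \to \Omega^{\infty}_{g}\MT$ is a map of simply connected spaces which is a homology isomorphism up to degree $n+1$. By Whitehead's theorem, it is an isomorphism on homotopy groups up to degree $n$. These groups are finitely generated, so the same holds after completion. Thus $\tau_{\leq n}\wh{\alpha}$ is an equivalence onto $\tau_{\leq n}\Omega^{\infty}_{g}\gM$. Together with (\ref{approx}), this proves Theorem \ref{main}. \qed

\medskip
The $\psi^a$ are infinite loop maps, so the isomorphism $\pi_n(\Omega^{\infty}_{g}\gM) \cong \pi_n(\gM)$ given by translation commutes with them. Theorem \ref{weights} now follows from Theorem \ref{main} and Proposition \ref{anweights}.

\subsection{The proof of Corollary \ref{cohomology}}

All cohomology is taken over $\Qbar$, with coefficients in $\Lambda := \bZ/p^r$ unless others are indicated. We omit Tate twists, since $G_0 = \ker \chi$ acts trivially on them. The first assertion holds because $H^n(\wh{\cM}_g) = H^n(\tau_{\leq n}\wh{\cM}_g)$.

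Put $d := n+l$. The cotangent lines at the marked points give a map $\cM_{g,j}(\bC) \to (\bC\bP^{\infty})^j$. Its homotopy fibre is the classifying space of the mapping class group with $j$ boundary components. By homological stability, this fibre maps to $B\Gamma_g$ by a homology isomorphism in degrees at most $d+1$. By the Leray--Hirsch theorem, for every $j$ the cohomology $H^{\leq d}(\cM_{g,j})$ is spanned by products of classes from $\cM_g$ with Chern classes of cotangent lines (compare \cite{BT}). All these products are $G_0$-invariant.

Let $Y := \cM_{g,j} \times_{\cM_g} \cC^l$, where $\cC^l$ is the $l$-fold fibre power. Let $Y_c \subset Y$ be the union of the partial diagonals of codimension at least $c$. These are the loci where some of the $l$ new points coincide with each other or with marked points. Then $Y_c - Y_{c+1}$ is a disjoint union of copies of $\cM_{g,j+l-c}$. Each copy is dense in a smooth closed substack $\Delta \cong \cM_{g,j} \times_{\cM_g} \cC^{l-c}$ of $Y$. Cohomology with supports gives exact sequences
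$$H^d_{Y_{c+1}}(Y) \to H^d_{Y_c}(Y) \to \bigoplus_{\Delta} H^{d-2c}(\cM_{g,j+l-c}).$$
The spanning classes found above extend to $G_0$-invariant classes on $\Delta$. The Gysin images of these extensions in $H^d_{Y_c}(Y)$ are invariant, and they map onto a spanning set of the right-hand group. By descending induction on $c$, the group $H^d_{Y_c}(Y)$ is spanned by invariant classes. For $c=0$, this says that $G_0$ acts trivially on $H^d(Y)$.

Since $j \geq 1$, the universal curve over $\cM_{g,j}$ has a section defined over $\bQ$. Restriction to the section and its Gysin map split $R\pi_*\Lambda$ as $\Lambda \oplus V[-1] \oplus \Lambda(-1)[-2]$. By the K\"unneth formula, $H^n(\cM_{g,j};V^{\otimes l})$ is a $G$-equivariant summand of $H^d(Y)$. \qed

\section{Conclusion: the Torelli map}\label{end}

In this section $p$ is odd. We abbreviate $\KSp_n(\bZ;\bZ_p)$ and $K_n(\bZ;\bZ_p)$ to $\KSp_n$ and $K_n$. The following facts are taken from \cite[\S 1]{FGV}.

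\begin{itemize}
\item[(a)] For $n>0$, the group $\KSp_n$ is zero if $n \equiv 0,1 \pmod 4$. The maps $c_B: \KSp_{4k-1} \to K_{4k-1}$ and $(c_B,c_H): \KSp_{4k-2} \to K_{4k-2} \times \bZ_p$ are isomorphisms. Here $c_H$ is evaluation of $\ch_{2k-1}$ of the Hodge bundle.
\item[(b)] The sequence $0 \to K_{4k-2} \to \KSp_{4k-2} \stackrel{c_H}{\to} \bZ_p(2k-1) \to 0$ is an extension of Galois modules, with trivial action on the kernel. The action factors through $\Gal(H/\bQ)$, where $H$ is the union of the $p$-Hilbert class fields of the fields $\bQ(\mu_{p^r})$. The extension is initial among the extensions of $\bZ_p(2k-1)$ by $p$-complete modules with trivial action of this group.
\end{itemize}

The Galois action on $\KSp_n$ comes from the \'etale homotopy type of $\cA_g$. Since the Torelli map is defined over $\bQ$, the maps $t_n$ are equivariant. We also need a fact about the $K$-theory of $\bZ$.

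\begin{itemize}
\item[(c)] The unit $\iota: \pi_n(\bS) \to K_n$ is surjective for $n = 4k-1$ and zero for $n = 4k-2$. The order of $K_{4k-2}$ is the $p$-part of $N_k$.
\end{itemize}

Indeed, $\iota$ is injective on the image of $J$ \cite{Qu} and kills the cokernel of $J$ \cite{Mit}. The orders of the $K$-groups are given in \cite[VI.10]{Wei}, and they rest on the theorems of Mazur--Wiles and Rost--Voevodsky.

\begin{lem}\label{betti}
The map $c_B \circ t_n$ is surjective for $n = 4k-1$ and zero for $n = 4k-2$.
\end{lem}

\pf Let $e: \gM \to \susp K \to \bS$ be $\omega$ followed by the constant map. For a surface bundle, $e \circ \alpha$ is the Becker--Gottlieb transfer followed by the constant map \cite{MT}. We use the index theorem of Dwyer, Weiss and Williams \cite{DWW}. For a smooth bundle of compact manifolds whose fibres have free homology, it says that the image of this transfer under $\Omega^{\infty}\Sigma^{\infty}S^0 \to K(\bZ)$ is the alternating sum of the flat bundles formed by the fibre homology groups.

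Apply this to $C(\bC) \to B(\bC)$. The bundles $H_0$ and $H_2$ are trivial, and $H_1$ is the symplectic representation. Passing to plus constructions and completing, we find
$$c_B \circ t_n = -\iota \circ e_* \quad \text{on } \pi_n(\gM), \ n \geq 1 .$$
The $2$-sphere defines a map $\bS \to \gM$, whose composite with $e$ has degree $2$, the Euler characteristic of $S^2$. Since $p$ is odd, $e_*$ is surjective. The lemma now follows from (c). \qed

\medskip
The next proof uses that the circle transfer $\partial$ on the powers of the Bott class is annihilated by Bernoulli denominators. This is classical (compare \cite{LS}), and we derive it from (\ref{cofibre}).

\begin{lem}\label{hodge}
The image of $c_H \circ t_{4k-2}$ is $N_k\bZ_p$.
\end{lem}

\pf Put $i := 2k-1$, and let $x \in H^2(K;\bZ_p)$ be the generator. The class $\kappa_i$ is the pullback of $x^i$ along $\omega \circ \alpha$. By Mumford's formula \cite{Mum}, $\ch_i$ of the Hodge bundle is rationally $\frac{B_{2k}}{(2k)!}\kappa_i$. So for $y \in \pi_{2i}(\gM)$ we have, up to a fixed sign,
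\begin{equation}\label{formula}
c_H(t_{2i}\,y) = \frac{N_k}{D_k} \cdot \frac{\langle x^i, \omega_* y\rangle}{i!}.
\end{equation}
The class $x^i/i!$ is a component of the Chern character of a line bundle on $\bC\bP^{\infty}$. By Bott's integrality theorem, it takes values in $\bZ_p$ on stable homotopy classes. The left-hand side of (\ref{formula}) lies in $\bZ_p$ by (a). Hence the image is contained in $\frac{N_k}{D_k}\bZ_p \cap \bZ_p = N_k\bZ_p$.

For the other inclusion, note that $\susp K$ is a ring spectrum on which $\psi^a$ acts by ring maps. Let $\beta \in \pi_2(\susp K)$ be the stabilization of the generator of $\pi_2(K)$. Then $\psi^a\beta^i = a^i\beta^i$ and $\langle x^i,\beta^i\rangle = i!$. The equivariance of (\ref{cofibre}) gives $\partial \circ \psi^a = a^{-1}\partial$, and so
$$(a^{2k}-1)\,\partial_*(\beta^i) = 0 .$$
Let $a$ be a topological generator of $\bZ_p^{\times}$. By von Staudt's theorems, $a^{2k}-1$ and $D_k$ have the same $p$-adic valuation. It is $1+v_p(2k)$ if $p-1$ divides $2k$, and $0$ otherwise. Thus $D_k\beta^i = \omega_*y$ for some $y \in \pi_{2i}(\gM)$. By (\ref{formula}), $c_H(t_{2i}\,y) = \pm N_k$. \qed

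\medskip
Theorem \ref{torelli} follows from (a) and Lemmas \ref{betti} and \ref{hodge}.

It remains to prove Corollary \ref{tate}. Let $J$ be the image of $t_{4k-2}$ and let $T$ be the group of Tate classes. The subgroup $J$ is $G$-stable, and by Theorem \ref{torelli} the equivariant map $c_H$ is injective on it. Therefore $J \subset T$. Complex conjugation acts on $T$ by $-1$ and on $K_{4k-2}$ by $+1$, so $c_H$ is injective on $T$ as well. We claim that a nonzero $c \in \bZ_p$ lies in $c_H(T)$ if and only if $c\,K_{4k-2} = 0$.

If $c\,K_{4k-2} = 0$, then $c_H$ is injective on the $G$-stable subgroup $c\,\KSp_{4k-2}$. This subgroup therefore consists of Tate classes, and its image contains $c$. Conversely, suppose that $z \in T$ and $c_H(z) = c$. Then
$$y \mapsto (cy - c_H(y)z,\ c_H(y)) \qquad \text{and} \qquad y \mapsto (0,\ c_H(y))$$
are both morphisms from the extension in (b) to the split extension $K_{4k-2} \oplus \bZ_p(2k-1)$. By the universal property they agree. Taking $y \in K_{4k-2}$, we get $c\,K_{4k-2} = 0$.

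So $c_H(T)$ is generated by the exponent of $K_{4k-2}$. On the other hand, $c_H(J) = N_k\bZ_p$ is generated by the order of $K_{4k-2}$, by (c). The index $[T:J]$ is the ratio of these two numbers, as Corollary \ref{tate} asserts. \qed

\end{document}
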